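\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{hypothesis}{Hypothesis}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Erf}{\operatorname{Erf}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\Coeff}{\operatorname{Coeff}}

\begin{document}

\title{Donaldson invariants of four-manifolds with $b_2^+=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moore and Witten conjectured that the Donaldson invariants of a simply connected four-manifold with $b_2^+=1$ are the sum of a regularized $u$-plane integral and an explicit combination of Seiberg--Witten invariants. Griffin, Malmendier and Ono completed the case of $\CP^2$. We prove the conjecture for every simply connected complex surface with $p_g=0$, in all chambers and for both gauge groups. For an arbitrary simply connected smooth four-manifold with $b_2^+=1$, we prove that the two sides differ by a metric-independent invariant of finite type. In particular, the Kotschick--Morgan conjecture is true. We also show that this difference always vanishes if the $\mathrm{SO}(3)$-monopole cobordism formula holds.
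\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Throughout, $X$ is a closed, oriented, simply connected smooth four-manifold with $b_2^+=1$ and signature $\sigma$. We write $L=H^2(X,\Z)=H_2(X,\Z)$, and we fix a component of the positive cone of $L\otimes\mathbb R$, called the forward cone. For a complex surface it is the component containing the ample classes. Let $\A(X)$ be the polynomial algebra over $\C$ on $L$, in degree $1$, and on the point class $x$, in degree $2$. The Donaldson invariants \cite{DK} are linear forms
\[
D^\omega_{X,w}:\A(X)\to\C .
\]
Here $w\in L$ lifts the second Stiefel--Whitney class of the gauge bundle, so that $w=0$ gives the $\mathrm{SU}(2)$ theory, and $\omega$ is the period point of the metric.

Moore and Witten \cite{MW} used the low energy description of supersymmetric gauge theory to predict these invariants. Their formula has two terms. The first is a regularized integral $Z^\omega_{\mathrm u}$ over the modular curve known as the $u$-plane. The second, $Z^\omega_{\SW}$, is an explicit linear combination of Seiberg--Witten invariants. Both are recalled in Section~\ref{uplane}.

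\begin{conjecture}[Moore and Witten \cite{MW}]
For all $X$ and $w$, and all $\omega$ off the walls, the remainder
\[
R^\omega_{X,w}:=D^\omega_{X,w}-Z^\omega_{\mathrm u}-Z^\omega_{\SW}
\]
is zero.
\end{conjecture}

For $\CP^2$ the Seiberg--Witten term vanishes. The conjecture was proved there by Malmendier and Ono \cite{MO} for $\mathrm{SO}(3)$, and by Griffin, Malmendier and Ono \cite{GMO} for $\mathrm{SU}(2)$. Malmendier \cite{Ma} treated $\CP^1\times\CP^1$. Korpas, Manschot, Moore and Nidaiev \cite{KoM,KMMN} evaluated the $u$-plane integral for general $L$, and they recovered formulas of G\"ottsche and Zagier \cite{GZ} for rational surfaces. For surfaces with $p_g>0$ there is no $u$-plane term, and G\"ottsche, Nakajima and Yoshioka \cite{GNY2} proved the corresponding conjecture of Witten. To our knowledge the non-rational surfaces with $p_g=0$, where both terms are present, have remained open. They include the Dolgachev surfaces and the Barlow surface.

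\begin{theorem}\label{Main}
The Moore--Witten conjecture is true for every simply connected compact complex surface with $p_g=0$.
\end{theorem}

The period point is not required to lie in the K\"ahler cone. This is possible because of a result about all smooth $X$. Kotschick and Morgan \cite{KM} conjectured that the wall-crossing terms of Donaldson invariants are given by polynomials which depend only on homotopy data. Assuming this, G\"ottsche \cite{Go} showed that they are the modular expressions $\Delta^w_\xi$ in (\ref{Delta}) below. His formula was proved in \cite{GNY1} for walls which meet the ample cone of a projective surface, using \cite{Moc} for walls which are not ``good''. Feehan and Leness \cite{FL1} derive the Kotschick--Morgan conjecture from a hypothesis on gluing maps. The introduction of \cite{GNY1} also reports a preprint of Chen and a lecture of Fr\o yshov announcing proofs. We know of no published unconditional proof. We have not seen Fr\o yshov's argument, and ours, which relies on his paper \cite{Fr}, may overlap with it.

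\begin{theorem}\label{Smooth}
The following are true for every $X$ and $w$.
\begin{enumerate}
\item For $\omega,\omega'$ off the walls, we have
\[
D^\omega_{X,w}-D^{\omega'}_{X,w}=\sum_{\substack{\xi\equiv w\ (2)\\ \xi\cdot\omega>0>\xi\cdot\omega'}}\Delta^w_\xi .
\]
In particular, the Kotschick--Morgan conjecture holds.
\item The remainder $R_{X,w}=R^\omega_{X,w}$ is independent of $\omega$.
\item There is a $k$ such that $R_{X,w}((x^2-4)^kz)=0$ for all $z\in\A(X)$.
\end{enumerate}
\end{theorem}

We do not prove unconditionally that $R_{X,w}=0$ for every smooth $X$. However, we reduce this to the $b_2^+=1$ form of the cobordism formula of Pidstrigach and Tyurin \cite{PT}. That formula is the input for the work of Feehan and Leness on Witten's conjecture \cite{FL1,FL2}, and we state it in Section~\ref{Conditional}.

\begin{theorem}\label{Cond}
If the $\mathrm{SO}(3)$-monopole cobordism formula holds, then the Moore--Witten conjecture is true for every $X$.
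\end{theorem}

Section~\ref{Functions} collects the modular forms we need. In Section~\ref{Background} we recall the known properties of both sides of the conjecture, and we give a criterion for Theorem~\ref{Smooth}. In Section~\ref{Corks} we verify the criterion by showing that a cork twist cannot change a wall-crossing term. In Section~\ref{Surfaces} we prove Theorem~\ref{Main} by comparing a given surface with $\CP^2$ blown up at ten points. Section~\ref{Conditional} proves Theorem~\ref{Cond}.

\section{Some modular forms and theta functions}\label{Functions}

Let $\tau=\tau_1+iy$ lie in the upper half-plane, and let $q=e^{2\pi i\tau}$. We use
\[
\vartheta_2=\sum_{n\in\Z}q^{(2n+1)^2/8},\qquad \vartheta_3=\sum_{n\in\Z}q^{n^2/2},\qquad \vartheta_4=\sum_{n\in\Z}(-1)^nq^{n^2/2},
\]
and the weight $2$ Eisenstein series $P=1-24\sum_{n\ge1}\sum_{d\mid n}dq^n$. Define
\begin{align*}
u&=\frac{\vartheta_2^4+\vartheta_3^4}{2\vartheta_2^2\vartheta_3^2},&
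h&=\tfrac12\vartheta_2\vartheta_3,&
T&=-\frac{P}{24h^2}+\frac u3,\\
u_D&=\frac{\vartheta_3^4+\vartheta_4^4}{2\vartheta_3^2\vartheta_4^2},&
g&=\vartheta_3\vartheta_4,&
T_D&=\frac{P}{6g^2}+\frac{u_D}3 .
\end{align*}
The functions $u_D,g,T_D$ are power series in $q$ with constant terms $1,1,\frac12$. The classical transformation laws give
\begin{align}
(u,h,T,\vartheta_4)(\tau+2)&=(-u,\ ih,\ -T,\ \vartheta_4),\label{T2}\\
(u,h,T,\vartheta_4)(-1/\tau)&=\Big(u_D,\ -\frac{i\tau g}2,\ T_D+\frac1{\pi i\tau g^2},\ \sqrt{-i\tau}\,\vartheta_2\Big).\label{Sinv}
\end{align}

The blowup series of Fintushel and Stern \cite{FS1} are elements $B_0=1+O(t^4)$ and $B_1=t-xt^3/6+O(t^5)$ of $\Q[x][[t]]$. In terms of theta functions (see \cite{GZ}), they are given by
\begin{equation}\label{Bj}
B_j(2u,t)=\frac{(-i)^je^{-Tt^2}}{\vartheta_4}\sum_{k\equiv j\,(2)}(-1)^{(k-j)/2}q^{k^2/8}e^{ikt/(2h)}.
\end{equation}
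By (\ref{T2}), a monomial $x^mt^n$ occurs in $B_j$ only if $2m\equiv n-j\pmod 4$. By (\ref{Sinv}) and Jacobi's inversion formula, we also have
\begin{equation}\label{BjD}
B_j(2u_D,t)=\frac{e^{-T_Dt^2}}{\vartheta_2}\sum_{k\text{ odd}}(-1)^{j(k+1)/2}q^{k^2/8}e^{-kt/g}.
\end{equation}
It follows that $B_1(2,t)=e^{-t^2/2}\sinh t$ and $B_1(-2,t)=e^{t^2/2}\sin t$.

Finally, let $\Erf(s)=2\int_0^se^{-\pi t^2}dt$, and let $\omega,\omega'$ be forward vectors of square $1$. For $\mu,\nu\in L\otimes\Q$ and $\mathbf z\in L\otimes\C$, put $b=\mathbf z/(2iy)$ and
\begin{multline*}
\Theta_{\mu,\nu}(\tau,\mathbf z)=\frac12\sum_{\lambda\in L+\mu}\Big[\Erf\big(\sqrt{2y}\,(\lambda+b)\cdot\omega\big)-\Erf\big(\sqrt{2y}\,(\lambda+b)\cdot\omega'\big)\Big]\\
\times q^{-\lambda^2/2}e^{2\pi i\lambda\cdot(\nu-\mathbf z)}.
\end{multline*}
The lattice $L$ is unimodular of rank $2-\sigma$, and Zwegers \cite[Ch.~2]{Zw} proved that
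\begin{equation}\label{Zwegers}
\Theta_{\mu,\nu}(-1/\tau,\mathbf z/\tau)=i(-i\tau)^{1-\sigma/2}e^{2\pi i\mu\cdot\nu-\pi i\mathbf z^2/\tau}\,\Theta_{-\nu,\mu}(\tau,\mathbf z).
\end{equation}
He takes $b=(\mathbf z-\bar{\mathbf z})/(2iy)$. His series is real analytic in $\mathbf z$, and (\ref{Zwegers}) is the part of his identity which does not involve $\bar{\mathbf z}$.

\section{Donaldson invariants and the $u$-plane}\label{Background}

We write $X_n=X\#n\overline{\CP}{}^2$, with exceptional classes $E_1,\dots,E_n$, and we write $E$ for the exceptional class of a single blowup. The letter $c$ always denotes a characteristic vector. A forward vector $\omega$ is \emph{regular}, or off the walls, if it is orthogonal to no nonzero $\xi\equiv w\pmod 2$ and to no $c$ with $c^2\ge\sigma+8$. We specify linear forms on $\A(X)$ by their values on $e^{px+\alpha}$, where $\alpha\in L\otimes\C$.

\subsection{The work of Kotschick--Morgan, Fintushel--Stern and G\"ottsche}

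The form $D^\omega_{X,w}$ is supported in degrees
\begin{equation}\label{degree}
d\equiv-w^2-3\pmod 4.
\end{equation}
It is natural under diffeomorphisms preserving the orientation and the forward cone, and $D^\omega_{X,w+2m}=(-1)^{m^2}D^\omega_{X,w}$. We use four further facts. In the first three, $w\notin2L$.

\smallskip
\noindent{\bf (D1)} (\cite{KM}; see \cite[\S1.1]{GNY1}.) There are linear forms $J_\xi$, indexed by the primitive $\xi\in L$ with $\xi^2<0$, such that
\begin{equation}\label{jumps}
D^\omega_{X,w}-D^{\omega'}_{X,w}=\sum_{\substack{\xi\equiv w\ (2)\text{ primitive}\\ \xi\cdot\omega>0>\xi\cdot\omega'}}(-1)^{((\xi-w)/2)^2}J_\xi .
\end{equation}
Thus $J_\xi$ is the total jump across the hyperplane $\xi^\perp$. We have $J_\xi(z)=0$ unless the \emph{level} $(\deg z+\xi^2+3)/4$ is a non-negative integer. In each degree, the walls are therefore locally finite.

\smallskip
\noindent{\bf (D2)} (\cite{FS1}.) For $z\in\A(X)$, $j\in\{0,1\}$ and regular $\omega\perp E$, we have
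\begin{equation}\label{blowup}
D^\omega_{X_1,w+jE}(e^{tE}z)=D^\omega_{X,w}(B_j(x,t)z).
\end{equation}

\noindent{\bf (D3)} (Ruberman; see \cite[Thm.~2.2]{FS1}.) Let $\rho$ be the class of an embedded sphere of square $-2$, with $w\cdot\rho=0$ and $w\not\equiv\rho\pmod 2$. If $\omega\in\rho^\perp$ is generic and $z$ is a polynomial in $x$ and $\rho^\perp$, then
\[
D^\omega_{X,w}(\rho^2z)=2D^\omega_{X,w+\rho}(z).
\]

Facts (D2) and (D3) are written in \cite{FS1} for $b_2^+>1$. That assumption serves to exclude reducible instantons on the complement of the spheres involved. Our conditions on $w$ and $\omega$ do the same; compare \cite{Go,GZ}. For $w\in2L$ we have the usual formula
\begin{equation}\label{SU2}
D^\omega_{X,w}(z)=D^{\omega\pm\epsilon E}_{X_1,w+E}(Ez)\qquad(0<\epsilon\ll1),
\end{equation}
which is the definition outside the stable range. The two signs give the same value, by the reflection in $E$.

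For $\xi\equiv w\pmod2$, define
\begin{equation}\label{Delta}
\begin{gathered}
\Delta^w_\xi(e^{px+\alpha})=(-1)^{((\xi-w)/2)^2}\Coeff_{q^0}\big(G\,q^{-\xi^2/8}e^{-i\xi\cdot\alpha/(2h)}\big),\\
G=i^{w^2+3}\,\vartheta_4^{\sigma+8}h^{-3}e^{2pu+T\alpha^2}.
\end{gathered}
\end{equation}
We have $\Delta^w_{-\xi}=-\Delta^w_\xi$. The lowest term is $\Delta^\xi_\xi(\alpha^d)=(-\xi\cdot\alpha/2)^d$, where $d=-\xi^2-3$. For primitive $\xi$, put $\widetilde J_\xi=\sum_{a>0\text{ odd}}\Delta^\xi_{a\xi}$.

\smallskip
\noindent{\bf (D4)} (G\"ottsche, Nakajima and Yoshioka \cite[\S5]{GNY1}.) If $X$ is a rational surface with canonical class $K$, and $\xi^\perp$ contains an ample class $H$ with $K\cdot H<0$, then $J_\xi=\widetilde J_\xi$.

\subsection{The two terms of Moore and Witten}\label{uplane}

Normalize $\omega^2=1$, and put $r=i\,\alpha\cdot\omega/(4\pi yh)$. The $u$-plane integral is
\begin{multline}\label{Zu}
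Z^\omega_{\mathrm u}(e^{px+\alpha})=\frac1{8\sqrt2}\int^{\mathrm{reg}}_{\Gamma^0(4)\backslash\mathbb H}\frac{d\tau_1\,dy}{\sqrt y}\;G\sum_{\lambda\in L+w/2}(-1)^{(\lambda-w/2)^2}(\lambda\cdot\omega+r)\\
\times e^{-2\pi y(\lambda\cdot\omega-r)^2}q^{-\lambda^2/2}e^{-i\lambda\cdot\alpha/h}.
\end{multline}
One expands in $p$ and $\alpha$, removes horocyclic neighborhoods of the cusps $\infty,0,2$, and lets these shrink. The limit exists \cite[\S3]{MW}. For $w=0$, this is the integral of \cite{GMO}, with the same normalization.

Each $c$ with $c^2\ge\sigma+8$ has two Seiberg--Witten invariants $\SW^\pm(c)$, one for each chamber of perturbations. We choose signs so that $\SW^-(c)-\SW^+(c)=1$ (see \cite{LL}). Put $\SW^\omega(c)=\SW^{\sgn(c\cdot\omega)}(c)$, and let all of these be zero if $c^2<\sigma+8$. The function $\SW^\omega$ is odd and has finite support. For odd $k$, the blowup formula \cite{FS2} says that
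\begin{equation}\label{SWblow}
\SW^\pm_{X_1}(c+kE)=\SW^\pm_X(c)\qquad\text{if }c^2-k^2\ge\sigma+7 .
\end{equation}
On a complex surface with canonical class $K$, and for $c^2\ge K^2=\sigma+8$, we have (see \cite{FM})
\begin{equation}\label{SWeff}
\SW^-(c)=\begin{cases}1&\text{if $(c+K)/2$ is effective,}\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\kappa(w,c)=(-1)^{(w^2+w\cdot c)/2}$. Let $N^w_c$ be the linear form which is supported in the degrees (\ref{degree}), and which is given there by
\begin{equation}\label{Nc}
-2\kappa(w,c)\Coeff_{q^0}\big(\vartheta_2^{\sigma+8}g^{-3}q^{-c^2/8}e^{2pu_D+T_D\alpha^2+c\cdot\alpha/g}\big).
\end{equation}
It vanishes if $c^2<\sigma+8$. The Seiberg--Witten term of \cite[\S7]{MW} is
\[
Z^\omega_{\SW}=\sum_c\SW^\omega(c)\,N^w_c .
\]
Since $u_D=1+O(q)$, each $N^w_c$ is annihilated by a power of $x^2-4$. Like $D$, both $Z_{\mathrm u}$ and $Z_{\SW}$ are multiplied by $(-1)^{m^2}$ when $w$ is replaced by $w+2m$.

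The next two statements go back to \cite{MW}, and the use of Zwegers's function is due to \cite{KoM}. We give proofs in order to fix the constants.

\begin{proposition}\label{Zuwall}
The form $Z^\omega_{\mathrm u}$ is supported in the degrees (\ref{degree}). For any forward $\omega,\omega'$, put $s(v)=\frac12(\sgn v\cdot\omega-\sgn v\cdot\omega')$, where $\sgn0=0$. Then
\[
Z^\omega_{\mathrm u}-Z^{\omega'}_{\mathrm u}=\frac12\sum_{\xi\equiv w\ (2)}s(\xi)\Delta^w_\xi+\sum_cs(c)N^w_c .
\]
\end{proposition}

\begin{proof}
By (\ref{T2}), the map $\tau\mapsto\tau+2$ multiplies the degree $d$ part of the integrand by $i^{-(d+w^2+3)}$. This map normalizes $\Gamma^0(4)$, so the first claim follows. We now work in a degree (\ref{degree}).

Choose a characteristic vector $K$, and put
\[
f=i^{-w\cdot K}\,G\,\Theta_{w/2,K/2}\big(\tau,\alpha/(2\pi h)\big).
\]
Differentiating $\Erf$ shows that the difference of the two integrands is $\frac1{4i}\partial_{\bar\tau}f$. By (\ref{Sinv}) and (\ref{Zwegers}), we have
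\begin{equation}\label{fS}
\tau^{-2}f(-1/\tau)=-8\,\vartheta_2^{\sigma+8}g^{-3}e^{2pu_D+T_D\alpha^2}\sum_c\kappa(w,c)\,\varrho(c)\,q^{-c^2/8}e^{c\cdot\alpha/g}.
\end{equation}
Here $\varrho(c)$ is half the bracket in $\Theta$, taken at $\lambda=c/2$ and $\mathbf z=i\alpha/(\pi g)$. Since $c^2\equiv\sigma\pmod8$, the right side has period $1$. As $f$ has period $2$, the form $f\,d\tau$ is invariant under $\Gamma^0(4)$.

By Stokes' theorem, each cusp contributes $\frac18$ of its width times the limit of the constant Fourier coefficient there. Only vectors with $\lambda^2$ bounded below contribute to this coefficient. For all but finitely many of them, $\lambda\cdot\omega$ and $\lambda\cdot\omega'$ have the same sign, and the bracket has Gaussian decay in $\sqrt y\,\lambda\cdot\omega$. We may therefore let $y\to\infty$ term by term, and half the bracket tends to $s(\lambda)$. The cusp $\infty$ has width $4$ and gives the first sum. The cusps $0$ and $2$ have width $1$, and by (\ref{fS}) each gives half of the second sum.
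\end{proof}

\begin{lemma}\label{Zblow}
Both $Z_{\mathrm u}$ and $Z_{\SW}$ satisfy (\ref{blowup}), for every $w$.
\end{lemma}

\begin{proof}
Since $\omega\cdot E=0$, the sum over the $E$-component of $\lambda$ factors out of (\ref{Zu}). By (\ref{Bj}), the integrand for $X_1$ is the integrand for $X$ times $B_j(2u,t)$. Similarly, (\ref{BjD}) gives
\[
\sum_{k\text{ odd}}N^{w+jE}_{c+kE}(e^{tE}z)=N^w_c(B_j(x,t)z),
\]
and we apply (\ref{SWblow}).
\end{proof}

\subsection{A criterion for Theorem~\ref{Smooth}}

The sum over $c$ in Proposition~\ref{Zuwall} cancels the change in $Z_{\SW}$. Hence, for $w\notin2L$, the remainder $R$ satisfies (\ref{jumps}) with $J_\xi-\widetilde J_\xi$ in place of $J_\xi$. It also satisfies (\ref{blowup}).

\begin{theorem}\label{Criterion}
Suppose that $J_\xi=\widetilde J_\xi$ for all $X$ and $\xi$. Then parts (1) and (2) of Theorem~\ref{Smooth} hold, and so do the following.
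\begin{enumerate}
\item[(a)] For every $w$, we have $R_{X_1,w+jE}(e^{tE}z)=R_{X,w}(B_j(x,t)z)$.
\item[(b)] If $X$ is a rational surface, then $R_{X,w}=0$ for every $w$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $w\notin2L$, parts (1), (2) and (a) follow from the preceding remarks. Let $w\in2L$. By Proposition~\ref{Zuwall}, the integral $Z^\omega_{\mathrm u}$ on $X_1$ is the average of its values at $\omega\pm\epsilon E$. So (\ref{SU2}) and Lemma~\ref{Zblow} give
\begin{equation}\label{Reven}
R^\omega_{X,w}(z)=R_{X_1,w+E}(Ez).
\end{equation}
This proves (2), and (1) then follows from Proposition~\ref{Zuwall}. To obtain (a), blow up once more and apply the known case to $w+E'$, where $E'$ is the new exceptional class.

For (b), part (a) shows that it suffices to treat $X_2$ with $w'=w+E_2$. The ruling of $X_1$ provides a sphere of square zero in a nonzero class $F$. Tubing $E_2$ to parallel copies of it, we obtain embedded spheres of square $-1$ in the classes $E_2+2kF$ for $k\ge0$. The reflection in such a class is induced by a diffeomorphism. It changes $w'$ by twice an odd multiple of the class, and this changes the sign of $R$. Hence $R_{X_2,w'}(x^m\alpha^n)=0$ whenever $\alpha\perp E_2+2kF$. A polynomial in $\alpha$ which vanishes on infinitely many hyperplanes is zero.
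\end{proof}

\section{The proof of Theorem~\ref{Smooth}}\label{Corks}

\subsection{Work of Fr\o yshov}

Let $\Sigma$ be an oriented integral homology sphere. Let $(\mathrm{CF},\partial)$ be its instanton Floer cochain complex over $\Q$, with finite-dimensional cohomology $\HF$. Counting trajectories to and from the trivial connection gives a map $\delta:\mathrm{CF}\to\Q$ and a cocycle $\delta'$. Evaluating $4\mu(x)$ on spaces of trajectories gives an endomorphism $v$ of $\mathrm{CF}$. Let $\mathcal Z\subset\HF$ be the common kernel of the maps $\delta v^n$, and let $\mathcal B\subset\mathcal Z$ be the span of the classes $v^n\delta'$. We need two results from \cite{Fr}.

\smallskip
\noindent{\bf (F1)} The map $v$ induces $U:\ker\delta\to\HF/\Q\delta'$, where $\ker\delta\subset\HF$, and an endomorphism $U$ of the reduced group $\mathcal Z/\mathcal B$. Orientation-preserving diffeomorphisms of $\Sigma$ commute with these maps, and they act unipotently on $\HF/\mathcal Z$ and on $\mathcal B$. (See \cite[\S3]{Fr}, applied to the mapping cylinder.)

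\smallskip
\noindent{\bf (F2)} There is a $k$ with $(U^2-64)^k=0$ on $\mathcal Z/\mathcal B$.

\subsection{Cork twists}

Let $X$ and $X'$ be two manifolds whose lattices are identified by an isometry preserving the forward cones. This also identifies the lattices of $X_n$ and $X_n'$. The idea of studying a cork through the action of its involution on Floer homology is due to Akbulut \cite{Ak}.

\begin{proposition}\label{Finite}
There is a $k$ such that
\[
\big(D^\omega_{X_n,w}-D^\omega_{X'_n,w}\big)\big((x^2-4)^kz\big)=0
\]
for all $n$, all $w\not\equiv0\pmod 2$, all regular $\omega$ and all $z\in\A(X_n)$.
\end{proposition}

\begin{proof}
The isometry is induced by an $h$-cobordism \cite{Wa,Kr}. The cork theorem \cite{CFHS,Mat,Ki} then gives
\[
X=W\cup_\Sigma C,\qquad X'=W\cup_\Sigma C^\iota .
\]
Here $C$ is contractible, $W$ is simply connected, and $C^\iota$ is $C$ attached by an orientation-preserving involution $\iota$ of $\Sigma$. Both lattices are identified with $H_2(W)$. We perform all blowups inside $W$, so that $\Sigma$ is unchanged. Take $k$ as in (F2).

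We first choose a metric, by stretching along a surface as in \cite{Sc}. Take a forward class in $H_2(W)$ whose ray is close to $\omega$, and represent it by a surface in $W$. Let $\theta$ be a connection form on the normal circle bundle whose curvature is an area form. For a suitable cylindrical metric on the normal bundle, the Thom class has a representative which is self-dual and which equals $d(e^{-s}\theta)$ at large radius $s$. Cutting it off far out, we obtain a closed form whose anti-self-dual part has arbitrarily small $L^2$ norm. Passing to the harmonic representative does not increase this norm. So, for the finitely many degrees under consideration, the period point lies in the chamber of $\omega$, whatever the metric is outside this neighborhood. Give $W$ a generic such metric with a cylindrical end.

In these degrees $W$ has no reducible instantons, and it has no flat connections because $w\not\equiv0$. Cut down the moduli spaces of $W$ by $z$. The zero-dimensional ones with irreducible limit define $\psi(z)\in\mathrm{CF}$, and those with trivial limit define a number $\psi_0(z)$. The standard counts of ends (see \cite[Ch.~7]{Do} and \cite[\S\S2--3]{Fr}) give
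\begin{gather}
\partial\psi(z)=0,\qquad\delta\psi(z)=0,\label{psi1}\\
4\psi(xz)\equiv v\psi(z)\pmod{\Q\delta'+\operatorname{im}\partial},\label{psi2}\\
D^\omega_{W\cup C,w}(z)=\phi_C(\psi(z))+\psi_0(z),\qquad\phi_C\,\partial=\pm\delta .\label{psi3}
\end{gather}
Let us recall why. Equations (\ref{psi1}) count the ends of the one-dimensional spaces with irreducible and with trivial limit. Breaking at the trivial connection costs three more dimensions, and so does not occur. For (\ref{psi2}), one moves the base point along the end as in \cite[\S3.2]{Fr}. Breaking at the trivial connection now contributes a multiple of $\psi_0(z)\delta'$. In (\ref{psi3}), the map $\phi_C$ counts instantons of index zero on $C$, and one stretches the neck. The only reducible instanton on $C$ is the trivial one, which is unobstructed and has index $-3$. It accounts for $\psi_0(z)$ and for $\pm\delta$. These two terms, with their signs, are the same for $C$ and $C^\iota$.

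Thus $\phi=\phi_C-\phi_{C^\iota}$ is a linear form on $\HF$, and
\[
(D_X-D_{X'})(z)=\phi(\psi(z)).
\]
Now change the identification of $\partial W$ with $\Sigma$ by $\iota$. This replaces $\psi$ by $\iota\psi$, and it interchanges $X$ and $X'$ because $\iota^2=1$. Therefore
\[
(D_X-D_{X'})(z)=\phi(\psi^-(z)),\qquad\text{where }\psi^-=\tfrac12(1-\iota)\psi .
\]
A unipotent involution is trivial. So (F1) shows that the $(-1)$-eigenspace of $\iota$ lies in $\mathcal Z$ and injects into $\mathcal Z/\mathcal B$. By (\ref{psi1}), (\ref{psi2}) and (F1), we have $4\psi^-(xz)=U\psi^-(z)$ in $\mathcal Z/\mathcal B$. Now (F2) gives $\psi^-((x^2-4)^kz)=0$.
\end{proof}

\subsection{Induction on the level}

We apply the following lemma to the two families $F=D_{X_n}-D_{X_n'}$ and $F=R_{X_n}$, for $n\ge0$. Each satisfies (\ref{blowup}) and is equivariant under the reflections in the $E_i$. Each satisfies (\ref{jumps}), with jumps which we call $\varepsilon_\xi$. The use of blowups to relate wall-crossing terms follows \cite{Go}.

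\begin{lemma}\label{Level}
Suppose that, on every $X_n$, all $\varepsilon_\xi$ vanish at levels below $\ell$. Let $\xi$ be a primitive class of negative square on $X_n$, let $z\in\A(X_n)$, and let $E=E_{n+1}$. Then the following hold whenever their terms have level $\ell$.
\begin{enumerate}
\item The value $\varepsilon_\xi(z)$ is the same on $X_n$ and on $X_{n+1}$.
\item We have $\varepsilon_\xi(z)=2\varepsilon_{\xi+E}(Ez)$.
\item We have $\varepsilon_{\xi+E}((E^3+xE)z)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\omega,\omega'$ for $X_n$ on opposite sides of $\xi^\perp$, close to a generic point of it. On $X_{n+1}$, they are separated only by the walls of the classes $a\xi+kE$ with $a>0$.

For $w=\xi$, the integer $a$ is odd and $k$ is even. All these classes except $\xi$ have smaller square, and hence lower level. So (\ref{blowup}) gives (1).

For $w=\xi+E$, both $a$ and $k$ are odd, and only $\xi\pm E$ have level $\ell$. The jump is therefore $\varepsilon_{\xi+E}-\varepsilon_{\xi-E}$. By the reflection in $E$, this equals $2\varepsilon_{\xi+E}$ on $E^jz$ for odd $j$. The coefficients of $t$ and $t^3$ in (\ref{blowup}) give (2) and (3).
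\end{proof}

\begin{proposition}\label{Invariance}
The jumps $J_\xi$ of $X$ and $X'$ are equal.
\end{proposition}

\begin{proof}
Take $F=D_{X_n}-D_{X'_n}$, and suppose that all jumps vanish below level $\ell$. By Proposition~\ref{Finite}, every $\varepsilon_\eta$ is annihilated by $(x^2-4)^k$. The lower powers of $x$ give lower levels. So at level $\ell$ we have
\begin{equation}\label{xpower}
\varepsilon_\eta(x^{2k}z')=0\qquad\text{for all }\eta,\ z'.
\end{equation}

Let $(\xi,z)$ have level $\ell$ on some $X_n$. Blow up $6k$ more times, rename the new classes $E_1,\dots,E_{6k}$, and put $\eta=\xi+E_1+\dots+E_{6k}$. Lemma~\ref{Level}(2) gives
\begin{equation}\label{product}
\varepsilon_\xi(z)=2^{6k}\varepsilon_\eta(E_1\cdots E_{6k}\,z).
\end{equation}

The class $\rho=E_i-E_j$ is represented by a sphere of square $-2$ in both manifolds, and $\eta\cdot\rho=0$. Apply (D3) with $w=\eta$ at two points of $\rho^\perp$ on opposite sides of $\eta^\perp$, close to a generic point of $\eta^\perp\cap\rho^\perp$. The walls crossed belong to classes $a\eta+b\rho$ with $a>0$ odd. On the left side of (D3), $b$ is even, and only $\eta$ has level $\ell$. On the right side, $b$ is odd and the degree is smaller by $2$, so all levels are below $\ell$. Hence, at level $\ell$,
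\begin{equation}\label{rho}
\varepsilon_\eta(\rho^2z')=0\qquad\text{for every polynomial $z'$ in $x$ and $\rho^\perp$}.
\end{equation}

Now use the identity
\[
3E_1E_2E_3=E_1^3+E_2^3+E_3^3-\tfrac12(E_1+E_2+E_3)\sum_{1\le i<j\le3}(E_i-E_j)^2 .
\]
The class $E_1+E_2+E_3$ is orthogonal to each of these $E_i-E_j$. So (\ref{rho}) and Lemma~\ref{Level}(3) allow us to replace $E_1E_2E_3$ in (\ref{product}) by $-\frac13x(E_1+E_2+E_3)$. Doing this for each of the $2k$ triples produces a multiple of $x^{2k}$. By (\ref{xpower}), we obtain $\varepsilon_\xi(z)=0$, which completes the induction.
\end{proof}

\subsection{Completion of the proof}

It remains to move an arbitrary wall to one covered by (D4).

\begin{lemma}\label{Lattice}
Let $L$ be a unimodular lattice with $b^+=1$, and let $\xi\in L$ be primitive with $\xi^2=-N<0$. Then $L\oplus\langle-1\rangle^{5N}$ has an orthogonal basis $H_0,E_1,E_2,\dots$ with $H_0^2=1$, $E_i^2=-1$ and $\xi=E_1+\dots+E_N$.
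\end{lemma}

\begin{proof}
If $N=1$, then the complement of $\xi$ is odd, indefinite and unimodular, so it is diagonal. Let $N>1$, and choose $v\in L$ with $v\cdot\xi=-1$. Adding a multiple of a positive vector in $\xi^\perp$, we may assume that $v^2\ge0$. By the four-square theorem, there is an $f\in\langle-1\rangle^5$ with first coordinate $1$ and $f^2=-1-v^2$. Then $E_N=v+f$ has square $-1$. The vector $\xi-E_N$ is primitive, lies in the unimodular lattice $E_N^\perp\subset L\oplus\langle-1\rangle^5$, and has square $-(N-1)$. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Smooth}]
Take $F=R_{X_n}$, so that $\varepsilon_\xi=J_\xi-\widetilde J_\xi$. We show by induction on the level that these vanish. By Lemma~\ref{Level}(2), we may assume that $N=-\xi^2\ge2$. By Lemma~\ref{Level}(1), we may blow up $5N$ more times. After changing the signs of some basis vectors, Lemma~\ref{Lattice} identifies the lattice and its forward cone with those of a blowup $Y$ of $\CP^2$, in such a way that $\xi=E_1-E_2-\dots-E_N$. For small $\epsilon>0$, the class
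\[
H=H_0-\epsilon\Big((N-1)E_1+\sum_{i\ge2}E_i\Big)
\]
is ample on $Y$, is orthogonal to $\xi$, and satisfies $K_Y\cdot H<0$. Proposition~\ref{Invariance} and (D4) give $J_\xi=\widetilde J_\xi$. Thus Theorem~\ref{Criterion} applies, and it proves (1) and (2).

By Donaldson's theorems on intersection forms \cite{DK}, the lattice $L$ is that of a rational surface $Y$. Since $R_Y=0$ and $Z_{\mathrm u}$ depends only on $L$, we have
\[
R_X=(D_X-D_Y)-Z_{\SW}(X)+Z_{\SW}(Y).
\]
Each of the three terms is annihilated by a power of $x^2-4$. For the first, this is Proposition~\ref{Finite}, combined with (\ref{SU2}) when $w\in2L$. This proves (3).
\end{proof}

\section{The proof of Theorem~\ref{Main}}\label{Surfaces}

A simply connected complex surface with $p_g=0$ is projective. If it is not rational, then it is a blowup of a minimal surface $S_0$ whose canonical class $K_0$ is nef and nonzero. Let $S$ be the blowup of $S_0$ at $K_0^2+1$ points. Then $K_S^2=-1$, and $L$ is the odd unimodular lattice $I_{1,10}$.

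By Theorem~\ref{Criterion}(a), it suffices to prove that $R_{S_0}=0$. For $w$ on $S_0$, we pass to the class $w$ on $S$ if $w$ is not divisible by $2$, and to $w+E_1$ if it is. The resulting class is neither divisible by $2$ nor characteristic. (If $K_0^2=0$, this uses that the form of $S_0$ is odd.) It therefore suffices to prove that
\begin{equation}\label{goal}
R_{S,w}=0\qquad\text{for }w\not\equiv0,K_S\pmod2 .
\end{equation}
Fix such a $w$. Call a forward class $H\in L$ \emph{admissible} if $w\cdot H$ is odd and $H$ is orthogonal to no class of square $-1$ or $-2$. Admissible classes are regular, and their rays are dense in the forward cone.

\subsection{Surfaces with $K^2=-1$}

Let $Y$ be the blowup of $\CP^2$ at ten distinct points of a smooth cubic. The following reduction is classical.

\begin{lemma}\label{Ample}
If $H$ is admissible, then $L$ can be identified with $H^2(Y,\Z)$ so that $H$ is ample and $K_Y\cdot H<0$.
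\end{lemma}

\begin{proof}
Among the diagonal bases $H_0,E_1,\dots,E_{10}$ with $H_0$ forward, choose one minimizing $a=H\cdot H_0$. We may write $H=aH_0-\sum b_iE_i$ with $b_1>\dots>b_{10}>0$. Put $C_j=3H_0-E_1-\dots-E_j$. The classes $H_0-E_1-E_2-E_3$ and $C_{10}$ have squares $-2$ and $-1$, and the reflections in them cannot decrease $a$. Hence $a>b_1+b_2+b_3$ and $H\cdot C_{10}>0$.

Identify this basis with the standard basis on $Y$, so that $C_{10}=-K_Y$ is the class of the cubic. Then $H$ is a positive combination of $H_0$, $H_0-E_1$, $2H_0-E_1-E_2$ and $C_3,\dots,C_{10}$. The first three are nef, and $C_j=C_{10}+\sum_{i>j}E_i$. So $H$ is positive on every irreducible curve other than the cubic and the $E_i$. It is positive on these too, and Nakai's criterion applies.
\end{proof}

\begin{lemma}\label{Effective}
Let $H$ be ample and admissible.
\begin{enumerate}
\item On $Y$, if $K_Y\cdot H<0$ and $c^2\ge-1$, then $(c+K_Y)/2$ is effective if and only if $c\cdot H>0$.
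\item On $S$, if $c^2>-1$, then $(c+K_S)/2$ is effective if and only if $c\cdot H>0$. Thus $\SW^H_S$ is supported on classes of square $-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Riemann--Roch and Serre duality, one of $(\pm c+K)/2$ is effective. So it suffices to show that effectivity implies $c\cdot H>0$. On $Y$, it gives $c\cdot H\ge-K_Y\cdot H>0$.

On $S$, let $c_0$ be the component of $c$ in $H^2(S_0,\Z)$. Then $c_0^2\ge c^2+K_0^2+1>K_0^2$. Since $K_0$ is nef, effectivity gives $c_0\cdot K_0\ge-K_0^2$. We have $c^2\ge7$, so if $c\cdot H<0$, then $-c$ and $-c_0$ are forward. The reverse Cauchy--Schwarz inequality then gives $c_0\cdot K_0<-K_0^2$, a contradiction. The last assertion follows from (\ref{SWeff}).
\end{proof}

\subsection{Work of Mochizuki}

The next proposition is the analogue for $p_g=0$ of a formula used in \cite{Moc,GNY2}, and its proof follows those works. We do not need to evaluate its coefficients. What matters is that they do not depend on the canonical class.

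\begin{proposition}\label{Mochizuki}
Let $L=I_{1,10}$. Fix $w\in L$, an element $z$ of degree $d$ as in (\ref{degree}), and $\Lambda\in L$ such that $\Lambda-w$ is characteristic and $\Lambda^2>d$. There are numbers $A(c)$, for $c^2\ge-1$, which depend only on these data and have the following property.

Let $V$ be a simply connected projective surface with lattice $L$ and canonical class $K$. Let $H$ be ample, with $w\cdot H$ odd and $\Lambda\cdot H>K\cdot H$. Suppose that the moduli space $M$ of $H$-stable sheaves of rank $2$ with $c_1=\Lambda+K$ and $4c_2-c_1^2=d+3$ is empty, or generically smooth of dimension $d$. Then
\[
D^H_{V,w}(z)=\sum_{\substack{(c+K)/2\text{ effective}\\ c^2\ge-1,\ c\cdot H<\Lambda\cdot H}}A(c).
\]
\end{proposition}

\begin{proof}
Since $c_1\cdot H$ is odd, there are no strictly semistable sheaves. By the theorem of Li and Morgan (see \cite[\S1.1]{GNY1}), we have
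\[
D^H_{V,c_1}(z)=(-1)^{(c_1^2+c_1\cdot K)/2}\int_M\mu(z).
\]
Every sheaf in $M$ has $H^2=0$ by stability, and its Euler characteristic is $\chi=(\Lambda^2+6-d)/4>0$.

Consider Mochizuki's spaces of stable pairs, each consisting of a sheaf and a nonzero section up to scalars. Integrate over their virtual classes the product of $\mu(z)$ and the $(\chi-1)$st power of the tautological class. For large values of the stability parameter, the space is empty. For small values, it is the virtual projective bundle of sections over $M$, and we obtain $\int_M\mu(z)$, up to the factor $\frac12$ coming from the automorphism $-1$.

The transition formula of \cite[Ch.~7]{Moc} (see \S1.2.1 of the arXiv version) holds in rank $2$ with no condition on $p_g$. It expresses the difference as a sum over the splittings $I_1(\beta)\oplus I_2(c_1-\beta)$ with $2\beta\cdot H<c_1\cdot H$. Here $I_i$ is an ideal sheaf of colength $n_i$, and the section lies in the first summand, so that $\beta$ is effective. Up to a universal constant, the contribution of $(\beta,n_1,n_2)$ is
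\begin{equation}\label{transition}
\int_{[|\beta|]^{\mathrm{vir}}\times V^{[n_1]}\times V^{[n_2]}}\operatorname*{Res}_{a=0}\ \frac{\mu(z)\,\mathsf m^{\chi-1}\,\Eu\big(\mathcal O(\beta)^{[n_1]}e^{\mathsf m-a}\big)}{\Eu(\mathcal N)}.
\end{equation}
In this formula $\zeta$ is the hyperplane class of $|\beta|$, and $\mathsf m=a+\zeta$. The class $\mu(z)$ is formed with $\mathcal F_1\oplus\mathcal F_2$, where $\mathcal F_1=I_1(\beta)e^{-a}$ and $\mathcal F_2=I_2(c_1-\beta)e^a$, and
\[
\mathcal N=-R\mathrm{Hom}(\mathcal F_1,\mathcal F_2)-R\mathrm{Hom}(\mathcal F_2,\mathcal F_1)+R\Gamma(\mathcal F_2)e^{\mathsf m}.
\]
The Euler class in the numerator cuts out the pairs of rank one \cite[Ch.~6]{Moc}.

Put $c=2\beta-K$ and $\xi=\Lambda-c=c_1-2\beta$. Then $n_1+n_2=\ell:=(d+3+\xi^2)/4$. Since $p_g=0$ and $\beta$ is effective, we have $h^2(\beta)=0$. The obstruction bundle on $|\beta|$ is $H^1(\beta)\otimes\mathcal O(1)$. So integration over $[|\beta|]^{\mathrm{vir}}$ extracts the coefficient of $\zeta^{(c^2+1)/8}$, and it gives zero if $c^2<-1$.

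Now separate from $\mu$ and $\mathcal N$ the terms which are present when $n_1=n_2=0$. By Riemann--Roch, for $z=e^{px+\alpha}$ they contribute, together with $\mathsf m^{\chi-1}$, the factor
\begin{equation}\label{prefactor}
(-1)^{1+(\xi^2+\xi\cdot K)/2}(2a)^{\xi^2+2}\,\mathsf m^{\chi-1}(\mathsf m+a)^{-1-((\Lambda+\xi)^2+1)/8}e^{-a\xi\cdot\alpha-a^2p}.
\end{equation}
The sign here, multiplied by the orientation sign $(-1)^{(c_1^2+c_1\cdot K)/2+((c_1-w)/2)^2}$, equals $-(-1)^{((\xi-w)/2)^2}$. Thus these factors do not involve $K$.

What remains is the coefficient of $\mathfrak q^\ell$ in a series $\mathcal I=\sum\mathfrak q^{n_1+n_2}\int_{V^{[n_1]}\times V^{[n_2]}}(\cdots)$, in which we may treat $a$ and $\mathsf m$ as independent. By the argument of \cite{EGL}, as extended in \cite[\S5]{GNY1} and \cite[\S4]{GNY2}, its coefficients are universal polynomials in $c_2(V)$ and the intersection numbers of $\xi,\Lambda,\alpha,K$. These polynomials are determined by disjoint unions of toric surfaces. The two tautological bundles in the integrand come from the classes $(K+\Lambda\mp\xi)/2$. So on a toric surface, localization gives $\mathcal I$ as the non-equivariant limit of
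\[
\prod_iZ\big(\epsilon_1^{(i)},\epsilon_2^{(i)},\ a+\xi_i/2,\ \mathsf m+\Lambda_i/2;\ \mathfrak q\,e^{(\alpha+px)_i}\big).
\]
The product is over the fixed points, and $Z$ is the instanton part of Nekrasov's partition function with one fundamental matter, normalized as in \cite[\S3]{GNY2}.

The function $\epsilon_1\epsilon_2\log Z$ is symmetric in $\epsilon_1,\epsilon_2$ and regular at the origin \cite{GNY2}. It is also invariant under $(\epsilon_1,\epsilon_2)\mapsto(-\epsilon_1,-\epsilon_2)$ \cite{Oh}. Its expansion therefore has no linear term, and it begins
\[
F_0+\epsilon_1\epsilon_2F_1+(\epsilon_1^2+\epsilon_2^2)F_2+\cdots .
\]
Sum over the fixed points and apply the localization formula on the surface. Then $F_0$ contributes $p$ and the intersection numbers of $\xi,\Lambda,\alpha$ with each other, while $F_1$ and $F_2$ contribute $c_2(V)$ and $K^2$. The numbers $K\cdot\xi$, $K\cdot\Lambda$ and $K\cdot\alpha$ could only come from the linear term, so they do not occur. For our surfaces $c_2(V)=13$ and $K^2=-1$. Hence the total contribution $A(c)$ of $\beta$ depends only on the stated data.
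\end{proof}

\subsection{Comparison with the rational surface}

\begin{proof}[Proof of Theorem~\ref{Main}]
We prove (\ref{goal}). Choose an admissible ample class $H$ on $S$. For large $d$, the moduli spaces of $H$-stable sheaves on $S$ are generically smooth of the expected dimension \cite{OG}. Fix such a $d$ and an element $z$ of degree $d$. Choose a forward $\Lambda$, with $\Lambda-w$ characteristic, so large that
\[
\Lambda^2>d,\qquad\Lambda\cdot H>K_S\cdot H,\qquad\Lambda\cdot H>|c\cdot H|\ \text{ whenever }\SW_S^H(c)\neq0 .
\]

Let $H'$ be any admissible class, and identify $L$ with $H^2(Y,\Z)$ as in Lemma~\ref{Ample}. Since $K_Y\cdot H'<0$, the moduli spaces on $Y$ are smooth of the expected dimension, and $\Lambda\cdot H'>K_Y\cdot H'$. By Lemma~\ref{Effective}(1) and (\ref{SWeff}), we have $\SW_Y^{H'}=0$. So $D^{H'}_{Y,w}=Z^{H'}_{\mathrm u}$ by Theorem~\ref{Criterion}(b), and Proposition~\ref{Mochizuki} gives
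\begin{equation}\label{ZuA}
Z^{H'}_{\mathrm u}(z)=\sum_{0<c\cdot H'<\Lambda\cdot H'}A(c)\qquad\text{for every admissible }H'.
\end{equation}
The sum is over $c^2\ge-1$. The identification with $Y$ depends on $H'$, but the numbers $A(c)$ do not.

Now let $c_0$ be characteristic of square $-1$. Choose a generic forward point of $c_0^\perp$, and orient $c_0$ arbitrarily. Take admissible classes $H_\pm$ very close to this ray with $\pm c_0\cdot H_\pm>0$. No class congruent to $w$ is a multiple of $c_0$, because $w\not\equiv0,K_S$. In particular, none of the classes $\Lambda-c$ is. So in passing from $H_-$ to $H_+$, the right side of (\ref{ZuA}) gains $A(c_0)$ and loses $A(-c_0)$, and no term $\Delta^w_\xi$ occurs in Proposition~\ref{Zuwall}. That proposition gives
\begin{equation}\label{AN}
A(c_0)-A(-c_0)=N^w_{c_0}(z)-N^w_{-c_0}(z).
\end{equation}

Finally, apply Proposition~\ref{Mochizuki} to $S$. By (\ref{SWeff}), the indicator function of effectivity is $\SW^H_S(c)$ plus the indicator function of $c\cdot H>0$. Using (\ref{ZuA}) for $H'=H$, we obtain
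\[
D^H_{S,w}(z)=Z^H_{\mathrm u}(z)+\sum_c\SW^H_S(c)A(c).
\]
The function $\SW^H_S$ is odd, and by Lemma~\ref{Effective}(2) it is supported on $c^2=-1$. So (\ref{AN}) identifies the last sum with $Z^H_{\SW}(z)$.

Thus $R_{S,w}$ vanishes in all large degrees. It is annihilated by $(x^2-4)^k$, and $x$ is invertible modulo this polynomial. Hence $R_{S,w}=0$.
\end{proof}

\subsection{Examples}

Let $X$ be a minimal simply connected surface of general type with $p_g=0$, and let $Y$ be a del Pezzo surface with the same intersection form. The only Seiberg--Witten invariants are $\SW_X^\omega(\mp K)=\pm1$. So Theorem~\ref{Main} reads
\[
D^\omega_{X,w}=D^\omega_{Y,w}+N^w_{-K}-N^w_K .
\]
For the gauge group $\mathrm{SU}(2)$, this becomes
\begin{multline*}
D^\omega_{X,0}(e^{px+\alpha})=D^\omega_{Y,0}(e^{px+\alpha})\\
+2^{K^2+1}\Big(e^{2p+\alpha^2/2}\sinh(K\cdot\alpha)+e^{-2p-\alpha^2/2}\sin(K\cdot\alpha)\Big).
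\end{multline*}
For the Barlow surface we have $K^2=1$. If $w=K$, then there are no walls in degree zero, and the moduli space on $Y$ is empty. We obtain $D_{X,K}(1)=-8$, which is $+8$ in the complex orientation. This is the invariant whose non-vanishing Kotschick \cite{Ko} used to distinguish $X$ from $Y$.

\section{The proof of Theorem~\ref{Cond}}\label{Conditional}

The following statement is assumed in this section only. Feehan and Leness \cite{FL1} derive formulas of this shape from their hypothesis on gluing maps.

\begin{hypothesis}[The $\mathrm{SO}(3)$-monopole cobordism formula]
Let $w\notin2L$, let $\Lambda-w$ be characteristic, and let $d<\Lambda^2-\sigma-3$ satisfy (\ref{degree}). Then, for regular $\omega$,
\[
D^\omega_{X,w}(x^m\alpha^{d-2m})=\sum_c\kappa(w,c)\,\SW^{\sgn((c-\Lambda)\cdot\omega)}(c)\,f_c(\alpha^2,c\cdot\alpha,\Lambda\cdot\alpha),
\]
where the polynomial $f_c$ depends only on $\sigma,c^2,c\cdot\Lambda,\Lambda^2,d,m$.
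\end{hypothesis}

Let the lattices of $X$ and $X'$ be identified. The function $\mathrm{sw}=\SW^\pm_X-\SW^\pm_{X'}$ does not depend on the sign. It is odd and has finite support. The forms $N^w_c$ have the same shape as the terms in the hypothesis. So for $\alpha\perp\Lambda$ we have
\begin{equation}\label{gamma}
(R_{X,w}-R_{X',w})(x^m\alpha^{d-2m})=\sum_c\mathrm{sw}(c)\,\kappa(w,c)\,\gamma_c(\alpha^2,c\cdot\alpha),
\end{equation}
where the polynomial $\gamma_c$ depends only on the same six numbers. Since $\kappa(w,-c)=(-1)^{d+1}\kappa(w,c)$, we may antisymmetrize the $\gamma_c$ so that $c$ and $-c$ contribute equally. As in \cite{FL2}, we control them by difference equations coming from blowups.

\begin{lemma}\label{Bound}
If $\sigma+8\le c^2\le-1$, then the degree of $\gamma_c$ in its second variable is bounded in terms of $\sigma$ and $c^2$ alone.
\end{lemma}

\begin{proof}
We use induction on $k=(c^2-\sigma-8)/8$. Let $Y_0$ be $\CP^2$ blown up at $10+8k$ points. Its lattice is $\langle-1\rangle\oplus II_{1,9+8k}$, where the second summand is even, so it has characteristic vectors of square $-1$. Any two of them have odd product, so their walls are disjoint in the forward cone. Choose one, $c_0$, whose wall bounds the region containing $H_0$. Let $Y_0'$ be $Y_0$ with its lattice identification changed by the reflection $\varphi$ in $c_0$.

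We have $\SW^{H_0}_{Y_0}=0$, by the argument of Lemma~\ref{Effective}(1). So $\mathrm{sw}(c')$ is $\pm1$ if $c'^2\ge\sigma(Y_0)+8$ and the wall of $c'$ separates $H_0$ from $\varphi H_0$, and it is zero otherwise. Its support consists of $\pm c_0$ and classes of square less than $-1$.

Blow up both surfaces $n=-1-c^2$ times, so that the signature is $\sigma$. By (\ref{SWblow}), the support of $\mathrm{sw}$ now consists of the classes $\pm c_0\pm E_1\pm\dots\pm E_n$, which have square $c^2$, and of classes with smaller $k$. Take $\Lambda$ to be a multiple of $c_0$ plus a primitive vector of the even lattice $c_0^\perp\subset H^2(Y_0,\Z)$. In this way we realize any prescribed values of $c\cdot\Lambda$ and $\Lambda^2$. Take $w=\Lambda+c_0+\sum E_i$, which is not divisible by $2$. The left side of (\ref{gamma}) vanishes by Theorem~\ref{Criterion}(b). Therefore, for $\alpha\perp\Lambda$, the sum
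\begin{equation}\label{difference}
\sum_{\epsilon_i=\pm1}\epsilon_1\cdots\epsilon_n\,\gamma_c\Big(\alpha^2,\ c_0\cdot\alpha+\sum_i\epsilon_iE_i\cdot\alpha\Big)
\end{equation}
is a linear combination of terms $\gamma_{c'}(\alpha^2,c'\cdot\alpha)$ with smaller $k$.

Restrict to a line $\alpha=\alpha_0+tv$ in $\Lambda^\perp\otimes\C$ with $v^2=v\cdot\alpha_0=0$, so that $\alpha^2$ is constant. The complement of $\Lambda,c_0,E_1,\dots,E_n$ contains a nondegenerate subspace of dimension at least $8$. So we can prescribe $\alpha_0^2$, $c_0\cdot v$ and the $E_i\cdot v$ freely. If $\gamma_c$ has degree $N\ge n$ in its second variable, then (\ref{difference}) has degree exactly $N$ in $t$ for generic choices. By induction, this degree is bounded in terms of $\sigma$ and $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Cond}]
Let $X'$ be a rational surface with the same lattice as $X$. By Theorem~\ref{Criterion}(a), we may replace both by blowups. By (\ref{SWblow}), we may thus assume that $b_2\ge2$ and that $\mathrm{sw}$ is supported on $c^2\le-1$.

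Choose $\Lambda_0\in L$ with $\Lambda_0^2>0$ and $\Lambda_0-w$ characteristic, and let $\alpha\perp\Lambda_0$. Apply (\ref{gamma}) on $X_2$, with the class $w'=w+E_1+E_2$ and with $\Lambda$ a large odd multiple of $\Lambda_0$. The vector $v=E_1+iE_2$ is isotropic and is orthogonal to $\alpha$ and $\Lambda$. By Lemma~\ref{Bound}, the degree in $t$ of $R_{X_2,w'}(x^m(\alpha+tv)^n)$ is bounded independently of $m$ and $n$. By Theorem~\ref{Criterion}(a), it follows that
\[
R_{X,w}\big(B_1(x,t)B_1(x,it)f(x)\alpha^n\big)
\]
is a polynomial in $t$, for every $f\in\C[x]$ and every $n$.

Suppose that the form $f\mapsto R_{X,w}(f(x)\alpha^n)$ is nonzero. It is annihilated by $(x^2-4)^k$. So there is an $f_0$ such that $f\mapsto R_{X,w}(ff_0\alpha^n)$ is a nonzero multiple of evaluation at $2$ or at $-2$. But
\[
B_1(\pm2,t)B_1(\pm2,it)=i\sinh t\,\sin t
\]
is not a polynomial. Hence $R_{X,w}(x^m\alpha^n)=0$ for all $\alpha\perp\Lambda_0$. There are infinitely many such hyperplanes, and so $R_{X,w}=0$.
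\end{proof}

\begin{thebibliography}{99}

\bibitem{Ak} S. Akbulut, \emph{A fake compact contractible $4$-manifold}, J. Differential Geom. \textbf{33} (1991).

\bibitem{CFHS} C. Curtis, M. Freedman, W.-C. Hsiang and R. Stong, \emph{A decomposition theorem for $h$-cobordant smooth simply-connected compact $4$-manifolds}, Invent. Math. \textbf{123} (1996).

\bibitem{Do} S. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge Univ. Press, 2002.

\bibitem{DK} S. Donaldson and P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford Univ. Press, 1990.

\bibitem{EGL} G. Ellingsrud, L. G\"ottsche and M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001).

\bibitem{FL1} P. Feehan and T. Leness, \emph{An $\mathrm{SO}(3)$-monopole cobordism formula relating Donaldson and Seiberg--Witten invariants}, Mem. Amer. Math. Soc. \textbf{256} (2018).

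\bibitem{FL2} P. Feehan and T. Leness, \emph{Superconformal simple type and Witten's conjecture}, arXiv:1408.5085.

\bibitem{FS1} R. Fintushel and R. Stern, \emph{The blowup formula for Donaldson invariants}, Ann. of Math. \textbf{143} (1996).

\bibitem{FS2} R. Fintushel and R. Stern, \emph{Immersed spheres in $4$-manifolds and the immersed Thom conjecture}, Turkish J. Math. \textbf{19} (1995).

\bibitem{FM} R. Friedman and J. Morgan, \emph{Algebraic surfaces and Seiberg--Witten invariants}, J. Algebraic Geom. \textbf{6} (1997).

\bibitem{Fr} K. Fr\o yshov, \emph{Equivariant aspects of Yang--Mills Floer theory}, Topology \textbf{41} (2002).

\bibitem{Go} L. G\"ottsche, \emph{Modular forms and Donaldson invariants for $4$-manifolds with $b_+=1$}, J. Amer. Math. Soc. \textbf{9} (1996).

\bibitem{GNY1} L. G\"ottsche, H. Nakajima and K. Yoshioka, \emph{Instanton counting and Donaldson invariants}, J. Differential Geom. \textbf{80} (2008).

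\bibitem{GNY2} L. G\"ottsche, H. Nakajima and K. Yoshioka, \emph{Donaldson $=$ Seiberg--Witten from Mochizuki's formula and instanton counting}, Publ. RIMS \textbf{47} (2011).

\bibitem{GZ} L. G\"ottsche and D. Zagier, \emph{Jacobi forms and the structure of Donaldson invariants for $4$-manifolds with $b_+=1$}, Selecta Math. \textbf{4} (1998).

\bibitem{GMO} M. Griffin, A. Malmendier and K. Ono, \emph{$\mathrm{SU}(2)$-Donaldson invariants of the complex projective plane}, arXiv:1209.2743.

\bibitem{Ki} R. Kirby, \emph{Akbulut's corks and $h$-cobordisms of smooth, simply connected $4$-manifolds}, Turkish J. Math. \textbf{20} (1996).

\bibitem{KoM} G. Korpas and J. Manschot, \emph{Donaldson--Witten theory and indefinite theta functions}, J. High Energy Phys. (2017).

\bibitem{KMMN} G. Korpas, J. Manschot, G. Moore and I. Nidaiev, \emph{Mocking the $u$-plane integral}, Res. Math. Sci. \textbf{8} (2021).

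\bibitem{Ko} D. Kotschick, \emph{On manifolds homeomorphic to $\CP^2\#8\overline{\CP}{}^2$}, Invent. Math. \textbf{95} (1989).

\bibitem{KM} D. Kotschick and J. Morgan, \emph{$\mathrm{SO}(3)$-invariants for $4$-manifolds with $b_2^+=1$, II}, J. Differential Geom. \textbf{39} (1994).

\bibitem{Kr} M. Kreck, \emph{$h$-cobordisms between $1$-connected $4$-manifolds}, Geom. Topol. \textbf{5} (2001).

\bibitem{LL} T.-J. Li and A. Liu, \emph{General wall crossing formula}, Math. Res. Lett. \textbf{2} (1995).

\bibitem{Ma} A. Malmendier, \emph{Donaldson invariants of $\CP^1\times\CP^1$ and mock theta functions}, arXiv:1008.0175.

\bibitem{MO} A. Malmendier and K. Ono, \emph{$\mathrm{SO}(3)$-Donaldson invariants of $\CP^2$ and mock theta functions}, Geom. Topol. \textbf{16} (2012).

\bibitem{Mat} R. Matveyev, \emph{A decomposition of smooth simply-connected $h$-cobordant $4$-manifolds}, J. Differential Geom. \textbf{44} (1996).

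\bibitem{Moc} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. \textbf{1972}, Springer, 2009; earlier version arXiv:math/0210211.

\bibitem{MW} G. Moore and E. Witten, \emph{Integration over the $u$-plane in Donaldson theory}, Adv. Theor. Math. Phys. \textbf{1} (1997).

\bibitem{OG} K. O'Grady, \emph{Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. \textbf{123} (1996).

\bibitem{Oh} R. Ohkawa, \emph{Wall-crossing between stable and co-stable ADHM data}, Lett. Math. Phys. \textbf{108} (2018).

\bibitem{PT} V. Pidstrigach and A. Tyurin, \emph{Localisation of the Donaldson's invariants along Seiberg--Witten classes}, arXiv:dg-ga/9507004.

\bibitem{Sc} C. Scaduto, \emph{Metric stretching and the period map for smooth $4$-manifolds}, preprint.

\bibitem{Wa} C. T. C. Wall, \emph{On simply-connected $4$-manifolds}, J. London Math. Soc. \textbf{39} (1964).

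\bibitem{Zw} S. Zwegers, \emph{Mock theta functions}, Ph.D. thesis, Utrecht, 2002.

\end{thebibliography}

\end{document}
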